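\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmrk*}{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Fourier convergence and diffeomorphisms]{Fourier convergence and $C^{1}$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every continuous function on the circle acquires a uniformly convergent Fourier series after composition with a suitable $C^{1}$ diffeomorphism, which can be taken arbitrarily $C^1$-close to the identity. This answers a question of Kozma and Olevski\u{\i}. We also determine exactly which moduli of continuity can be imposed on the derivative of the diffeomorphism.
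\end{abstract}

\maketitle

\section{Introduction}

How much must the circle be distorted in order to repair the Fourier series of a continuous function? Denote by $U$ the space of functions on the circle $\T$ whose Fourier partial sums $S_n$ converge uniformly. A classical theorem of P\'al \cite{P14} and Bohr \cite{B35} provides, for each real $f\in C(\T)$, a homeomorphism $\phi$ with $f\circ\phi\in U$. Other constructions are due to Saakyan \cite{S79} and to Kahane and Katznelson \cite{KK83}, the latter covering complex functions as well; see the survey \cite{O85}.

These homeomorphisms are typically singular, and Luzin asked whether that is unavoidable \cite[chapter 4, \S12]{B64}. Kozma and Olevski\u{\i}, who had studied random changes of variable in \cite{KO98}, showed that it is not \cite{KO22}.

\begin{thm}[Kozma--Olevski\u{\i}]\label{thm:KO}
Let $f\in C(\T)$ be real and let $p<\infty$. Then $f\circ\phi\in U$ for some absolutely continuous homeomorphism $\phi$ with $\phi'\in L^{p}$.
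\end{thm}

They asked whether $\phi$ can be made Lipschitz, and repeated the question in \cite[\S7]{KO23}. We prove that it can even be made continuously differentiable.

\begin{thm}\label{thm:main}
Let $f\in C(\T)$ be real or complex and let $\eps>0$. Then there is a $C^{1}$ diffeomorphism $\phi$ of $\T$ with $\|\phi'-1\|_\infty\le\eps$ such that $f\circ\phi\in U$.
\end{thm}

In the opposite direction there is an example of Kahane and Katznelson \cite[exemple 5]{KK83}, which we quote in the form given in \cite[theorem 5]{KO23}: for each $\alpha>0$ there is a continuous $f$ which no $\phi\in C^{1+\alpha}$ with $\phi'(0)\ne0$ brings into $U$. We warn the reader that the earlier account, in the arXiv version of \cite{KO22}, cites this example as excluding $C^{1}$. Theorem \ref{thm:main} shows that this stronger formulation is incorrect. There is an obstruction to $C^1$ for \emph{bounded} functions; see the end of \S\ref{sec:resonance}.

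The next theorem finds the exact boundary. By a \emph{modulus} we mean a continuous, nondecreasing, subadditive function on $[0,\infty)$ which vanishes at $0$ and only there. We write $\omega_f(h)=\sup_{|x-y|\le h}|f(x)-f(y)|$.

\begin{thm}\label{thm:sharp}
For any two moduli $\omega$ and $\Omega$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\displaystyle\lim_{h\to0}\omega(h)\log\frac{1}{\Omega(h)}=0$.
\item For every $f$ with $\omega_f=O(\omega)$ and every $\eps>0$ there is a $C^1$ diffeomorphism $\phi$ with $\|\phi'-1\|_\infty\le\eps$, $\omega_{\phi'}\le\eps\Omega$ and $f\circ\phi\in U$.
\item For every real $f$ with $\omega_f=O(\omega)$ there is an absolutely continuous homeomorphism $\phi$ with $\|\phi'(\cdot+h)-\phi'\|_{1}=O(\Omega(h))$ and $f\circ\phi\in U$.
\end{enumerate}
\end{thm}

For $\Omega(h)=h^{\alpha}$, condition (i) is the Dini--Lipschitz condition, under which no change of variable is needed at all. The choice $\Omega=\omega$ always satisfies (i), so theorem \ref{thm:main} is the case $\Omega(h)=\omega(h)=\omega_f(h)+h$. On the other hand, for any $\Omega$ the modulus $\omega=1/(2-\log\min\{\Omega,1\})$ violates (i). Hence theorem \ref{thm:main} is optimal: no modulus of continuity for $\phi'$ can be prescribed in advance, not even in the mean. In particular, $\phi'$ cannot be required to have bounded variation.

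If a bi-Lipschitz map is enough, then $f$ need not be continuous, and the best possible bound on the partial sums can be found up to an additive constant.

\begin{thm}\label{thm:bounded}
Let $0<\eps\le\frac12$. For every measurable $f$ with $\|f\|_\infty\le1$ there is a bi-Lipschitz homeomorphism $\phi$ with $\|\phi'-1\|_\infty\le\eps$ and
\[
\sup_n\|S_n(f\circ\phi)\|_\infty\le\frac{4}{\pi^2}\log\frac1\eps+C.
\]
Conversely, for some such $f$ the left hand side is at least $\frac4{\pi^2}\log\frac1\eps-C$ for every such $\phi$. Here $C$ is an absolute constant.
\end{thm}

We remark that the proofs of the positive statements apply verbatim to functions with values in a separable Hilbert space, with $|\cdot|$ read as the norm. Taking $f=(c_kf_k)_k\in\ell^2$ with small $c_k>0$, we see that one diffeomorphism in theorem \ref{thm:main} can serve countably many functions $f_k$.

After a sketch of the argument in \S\ref{sec:sketch}, we construct a single correction in \S\ref{sec:family} and \S\ref{sec:random}. In \S\ref{sec:compose} we compose infinitely many corrections and obtain the positive statements. The negative ones are proved in \S\ref{sec:resonance}. Theorem \ref{thm:KO} is not used.

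\section{A sketch of the argument}\label{sec:sketch}

A partial sum of a bounded function $g$ can be large only if $g$ resonates with a single frequency over many periods. We therefore look for a $\phi$ such that $g=f\circ\phi$ satisfies
\begin{equation}\label{eq:goal}
\bigg|\frac1{|I|}\int_Ig(x)e^{2\pi i\xi x}\,dx\bigg|\le C(\eps|\xi||I|)^{-1/50}
\end{equation}
for all arcs $I$ and all frequencies $\xi$.

We take three ideas from \cite{KO22}. One should randomise $\phi^{-1}$ rather than $\phi$. The randomness should be placed where the Haar coefficients of $f$ are large. Finally, the boundedness of $f$ limits the number of such places, through a condition of BMO type. In \cite{KO22} the distortions at different scales accumulate, and the John--Nirenberg inequality gives $\phi'\in L^p$. Our task is to prevent this accumulation.

We first aim only at making the left hand side of (\ref{eq:goal}) smaller than a fixed $\delta$ once $|\xi||I|$ is large. Then only those dyadic intervals matter on which $f$ has energy at least $\delta^2$ at the relevant scales, and they satisfy a Carleson packing condition. We shift the bulk of each such interval rigidly, by a random amount, which multiplies its contribution to the integral by a random phase. The stretching needed for the shift takes place near the two ends, and only at points which are covered by few smaller intervals of the family. That there are enough such points is the familiar principle that Carleson families are sparse, see \cite[\S6]{LN19}.

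This choice has two effects. Each point is stretched a bounded number of times, so the map is Lipschitz. Further, the shape of the map on a given dyadic interval is influenced by a bounded number of larger intervals. A union bound disposes of these, and the Lov\'asz local lemma then treats all locations and scales at once.

The property obtained for one $\delta$ survives any further change of variable whose derivative is close enough to $1$. We can therefore compose corrections for a sequence $\delta_j\to0$, and this gives (\ref{eq:goal}). To get a $C^1$ map we smooth the $j^{\textrm{th}}$ correction, so that it acts only up to some frequency $N_j$. Higher frequencies are left to the later, weaker corrections, and the continuity of $f$ pays for the loss.

\subsection*{Notation}
We take $\T=\R/\Z$ and write $e(x)=e^{2\pi ix}$. Functions on $\T$ are periodic functions on $\R$. Homeomorphisms are increasing bijections of $\R$ with $\phi(x+1)=\phi(x)+1$; reversing the orientation gives nothing new, as $S_n$ commutes with reflection. The inequality $\|\phi'-1\|_\infty\le\eps$ means that $\phi(x)-x$ is $\eps$-Lipschitz. A power of two may have a negative exponent. Unless stated otherwise, $C$ denotes absolute constants.

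\section{A family of perturbations}\label{sec:family}

In this section and the next we fix a measurable $f$ with $|f|\le1$ and two powers of two
\[
0<\eta\le\delta=2^{-a}\le\delta_1,
\]
where $\delta_1$ is a sufficiently small absolute constant, itself a power of two. For an interval $J$, a real $\xi$ and a real function $u$ put
\[
T(J,\xi,u)\coloneqq\int_Jf(y)\,e\big(\xi(y+u(y))\big)\,dy.
\]
We will often use the following observation.
\begin{equation}\label{eq:stable}
\parbox{0.85\textwidth}{If the phase $\xi(y+u(y))$ is changed by a function whose oscillation on $J$ is at most $\theta$, then $|T(J,\xi,u)|$ changes by at most $2\pi\theta|J|$.}
\end{equation}

A dyadic interval of rank $k\ge0$ is an interval $[i2^{-k},(i+1)2^{-k})\subseteq[0,1)$. Let $E_kf$ be the function which on each such interval equals the mean of $f$ over it. Define the integer $\nu(k)$ and the function $\Delta_k$ by
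\[
2^{\nu(k)}=2^k\eta^{-1}\delta^{-5},\qquad\Delta_k\coloneqq E_{\nu(k)+a}f-E_{\nu(k)-a}f.
\]
Note that $\nu(k)-a\ge k$. Intervals of rank $k$ will be responsible for the frequencies of size about $2^{\nu(k)}$.

\begin{defn*}
A dyadic interval $Q$ of rank $k$ is \emph{active} if $\int_Q|\Delta_k|^2>\delta^2|Q|$. The set of active intervals is denoted by $\mathcal A$.
\end{defn*}

The other intervals need no treatment.

\begin{lem}\label{lem:inactive}
Let $Q\notin\mathcal A$ have rank $k$, let $2^{\nu(k)}\le|\xi|\le2^{\nu(k)+1}$ and let $u$ be $\eta$-Lipschitz. Then $|T(Q,\xi,u)|\le C\delta|Q|$.
\end{lem}

\begin{proof}
Write $\nu=\nu(k)$ and $\psi(y)=y+u(y)$, and decompose
\[
f=(f-E_{\nu+a}f)+\Delta_k+E_{\nu-a}f.
\]
The first term is bounded by $2$ and has mean zero on each dyadic interval of length $\delta2^{-\nu}$. On such an interval $\xi\psi$ oscillates by at most $4\delta$, so this term contributes at most $C\delta|Q|$. The second contributes at most $\delta|Q|$, by Cauchy--Schwarz. The third is bounded by $1$ and is constant on each dyadic interval $R$ of length $2^{-\nu}/\delta$, and
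\[
\bigg|\int_Re(\xi\psi)\bigg|\le\bigg|\int_Re(\xi\psi)\psi'\bigg|+\eta|R|\le\frac1{|\xi|}+\eta|R|\le2\delta|R|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:packing}
For every dyadic interval $R$,
\[
\sum_{Q\in\mathcal A,\,Q\subseteq R}|Q|\le2a\delta^{-2}|R|.
\]
\end{lem}

\begin{proof}
Let $r$ be the rank of $R$. The sum is at most $\delta^{-2}\sum_{k\ge r}\int_R|\Delta_k|^2$. Each of these $\Delta_k$ is a sum of differences $E_{i+1}f-E_if$ with $i\ge r$. The differences are orthogonal on $R$, and each appears for at most $2a$ values of $k$. Hence $\sum_{k\ge r}\int_R|\Delta_k|^2\le2a\int_R|f|^2\le2a|R|$.
\end{proof}

For a dyadic $Q$, let $Q^-$ and $Q^+$ be its leftmost and rightmost dyadic subintervals of length $\delta|Q|$, and put
\[
Q^*\coloneqq Q\setminus(Q^-\cup Q^+),\qquad H_Q\coloneqq\tfrac12\eta\delta^4|Q|.
\]

\begin{lem}\label{lem:plateau}
There are Lipschitz functions $b_Q$ on $[0,1]$, $Q\in\mathcal A$, with the following properties.
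\begin{enumerate}[(i)]
\item $0\le b_Q\le H_Q$ everywhere, $b_Q=H_Q$ on $Q^*$, and $b_Q=0$ outside the interior of $Q$.
\item $\sum_{Q\in\mathcal A}|b_Q'|\le\eta$ almost everywhere.
\item For every dyadic $J$ there are at most $\delta^{-3}$ active $Q\supsetneq J$ for which $b_Q$ is not constant on $J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d_Q(y)$ be the number of active $Q'$ with $y\in Q'\subseteq Q$. For $y\in Q^\pm$, at most $a$ of these $Q'$ are not contained in $Q^\pm$. By lemma \ref{lem:packing}, the mean of $d_Q$ over $Q^\pm$ is therefore at most $a+2a\delta^{-2}\le\frac12\delta^{-3}$. So the sets
\[
G_Q^\pm\coloneqq\{y\in Q^\pm:d_Q(y)\le\delta^{-3}\}
\]
have measure at least $\frac12\delta|Q|$. Define
\[
b_Q(y)\coloneqq H_Q\bigg(\frac{|G_Q^-\cap[0,y]|}{|G_Q^-|}-\frac{|G_Q^+\cap[0,y]|}{|G_Q^+|}\bigg).
\]
Property (i) is clear. Almost everywhere we have $|b_Q'|\le\eta\delta^3$, and $b_Q'=0$ outside $G_Q\coloneqq G_Q^-\cup G_Q^+$.

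Fix $y$. As $Q$ runs over the active intervals with $y\in G_Q$, the numbers $d_Q(y)$ are distinct positive integers not exceeding $\delta^{-3}$. So there are at most $\delta^{-3}$ such $Q$, which gives (ii).

If $Q\supsetneq J$ and $b_Q$ is not constant on $J$, then $G_Q$ meets $J$. Hence at most $\delta^{-3}$ active $Q'$ satisfy $J\subsetneq Q'\subseteq Q$. In other words, $Q$ is among the $\delta^{-3}$ smallest active intervals strictly containing $J$. This gives (iii).
\end{proof}

For $t=(t_Q)\in[0,1]^{\mathcal A}$ we now define
\[
u_t\coloneqq\sum_{Q\in\mathcal A}t_Qb_Q.
\]
The series converges uniformly by (i), and $u_t$ is $\eta$-Lipschitz by (ii). It vanishes at $0$ and at $1$, and we extend it periodically.

\section{Random shifts}\label{sec:random}

We need two standard results from probability.

The first is the bounded differences inequality \cite{M89}. Let $X$ be a real function of $m$ independent variables, and assume that changing one variable changes $X$ by at most $\kappa$. Then $\mathbb P(X>\mathbb EX+s)\le\exp(-2s^2/(m\kappa^2))$ for $s>0$.

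The second is the Lov\'asz local lemma \cite{EL75}, \cite[chapter 5]{AS16}. Consider finitely many events, each determined by some of a family of independent variables. Assume that each event has probability at most $p$ and shares variables with at most $d$ of the others. If $3p(d+1)\le1$, then with positive probability none of the events occurs.

\begin{lem}\label{lem:dyadic}
There is a $t\in[0,1]^{\mathcal A}$ such that $|T(J,\xi,u_t)|\le C\delta|J|$ for every dyadic $J$ and every $\xi$ in
\[
\Xi_J\coloneqq\{\xi\in\R:\delta^{-11}\le\eta|\xi||J|\le2\delta^{-11}\}.
\]
\end{lem}

\begin{proof}
In the first three steps $J$ is fixed. Define $k$ by $2^{-k}=\delta^6|J|$. Then $\Xi_J$ is exactly the range $2^{\nu(k)}\le|\xi|\le2^{\nu(k)+1}$ of lemma \ref{lem:inactive}.

\emph{Step 1: few frequencies matter.} Let $\Gamma=(\delta/|J|)\Z$. The endpoints of $\Xi_J$ lie in $\Gamma$, and moving $\xi$ by at most $\delta/|J|$ changes the phase by a function of oscillation at most $2\delta$ on $J$. By (\ref{eq:stable}) it is enough to consider $\xi\in\Gamma\cap\Xi_J$.

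Divide $J$ into $\delta^{-12}$ cells $P$ of equal length. Parseval's identity on an interval of length $|J|/\delta$ containing $P$ gives
\[
\sum_{\xi\in\Gamma}|T(P,\xi,0)|^2=\frac{|J|}{\delta}\int_P|f|^2\le\delta^{-13}|P|^2.
\]
Let $\Gamma_J$ be the set of $\xi\in\Gamma\cap\Xi_J$ such that $|T(P,\xi,0)|>\delta|P|$ for at least one cell. Each cell accounts for at most $\delta^{-15}$ frequencies, so
\begin{equation}\label{eq:Gamma}
\#\Gamma_J\le\delta^{-27}.
\end{equation}
For $\xi\in\Xi_J$, the oscillation of $\xi u_t$ on a cell is at most $\eta|\xi|\delta^{12}|J|\le2\delta$. Applying (\ref{eq:stable}) to each cell, we see that the frequencies in $(\Gamma\cap\Xi_J)\setminus\Gamma_J$ satisfy the required estimate for every $t$. It remains to handle $\xi\in\Gamma_J$.

\emph{Step 2: few variables matter.} Put
\[
\mathcal L_J\coloneqq\{Q\in\mathcal A:Q\subseteq J,\ |Q|\ge\delta^8|J|\},\qquad v_t\coloneqq\sum_{Q\in\mathcal L_J}t_Qb_Q.
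\]
On $J$, the difference $u_t-v_t$ comes from intervals shorter than $\delta^8|J|$ and from intervals strictly containing $J$. The short intervals contribute, in total, a function with values between $0$ and $\frac12\eta\delta^{12}|J|\le\delta/|\xi|$.

Of the intervals containing $J$ we need only consider those counted in lemma \ref{lem:plateau}(iii), since the others contribute a constant. Let $W_J$ be the set of all sums $\sum s_Qb_Q$ over these intervals with $s_Q\in\delta^{12}\Z\cap[0,1]$. This set does not depend on $t$, and
\begin{equation}\label{eq:W}
\#W_J\le(\delta^{-12}+1)^{\delta^{-3}}.
\end{equation}
Rounding the corresponding $t_Q$ to multiples of $\delta^{12}$ changes $u_t$ by a $\delta^{12}\eta$-Lipschitz function, whose oscillation on $J$ is at most $2\delta/|\xi|$. So by (\ref{eq:stable}), for every $t$ there is a $w\in W_J$ such that
\[
|T(J,\xi,u_t)|\le|T(J,\xi,v_t+w)|+C\delta|J|\qquad\forall\xi\in\Xi_J.
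\]

The function $v_t+w$ is $\eta$-Lipschitz by lemma \ref{lem:plateau}(ii). Split $J$ into its $\delta^{-6}$ subintervals of rank $k$, and let $\mathcal A_J\subseteq\mathcal L_J$ be the set of the active ones. We apply lemma \ref{lem:inactive} to the inactive ones, and the trivial bound to the ends $Q^\pm$ of the active ones. This gives
\begin{equation}\label{eq:X}
|T(J,\xi,u_t)|\le X_{\xi,w}(t)+C\delta|J|,\qquad X_{\xi,w}(t)\coloneqq\bigg|\sum_{Q\in\mathcal A_J}T(Q^*,\xi,v_t+w)\bigg|.
\end{equation}
Thus $J$ satisfies the conclusion of the lemma unless $t$ belongs to
\[
B_J\coloneqq\{t:X_{\xi,w}(t)>3\delta|J|\text{ for some }\xi\in\Gamma_J\text{ and some }w\in W_J\}.
\]
Since we allow all $w\in W_J$, the set $B_J$ is determined by the coordinates in $\mathcal L_J$ alone. It is open in the product topology.

\emph{Step 3: the probability of $B_J$.} Let the $t_Q$ be independent and uniform in $[0,1]$. Fix $\xi\in\Gamma_J$ and $w\in W_J$, and condition on all the $t_Q$ with $Q\notin\mathcal A_J$. For $Q\in\mathcal A_J$ we have $b_Q=H_Q$ on $Q^*$, while the other functions $b_{Q'}$ of rank $k$ vanish there. Hence
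\[
X_{\xi,w}=\bigg|\sum_{Q\in\mathcal A_J}e(\xi H_Qt_Q)Z_Q\bigg|,\qquad|Z_Q|\le|Q|=\delta^6|J|,
\]
where the $Z_Q$ are fixed by the conditioning. Now $|\xi|H_Q=\frac12\eta|\xi|\delta^{10}|J|\ge1/(2\delta)$, so
\[
|\mathbb E\,e(\xi H_Qt_Q)|\le\frac1{\pi|\xi|H_Q}\le\delta.
\]
The sum therefore has mean of size at most $\delta|J|$, and its variance is at most $\sum|Z_Q|^2\le\delta^6|J|^2$. It follows that $\mathbb EX_{\xi,w}\le2\delta|J|$. The bounded differences inequality, with $m\le\delta^{-6}$, $\kappa=2\delta^6|J|$ and $s=\delta|J|$, gives
\[
\mathbb P(X_{\xi,w}>3\delta|J|)\le\exp(-\tfrac12\delta^{-4}).
\]
We integrate out the conditioning and use (\ref{eq:Gamma}) and (\ref{eq:W}). If $\delta_1$ is small enough, we get
\[
\mathbb P(B_J)\le\delta^{-27}(\delta^{-12}+1)^{\delta^{-3}}\exp(-\tfrac12\delta^{-4})\le\exp(-\tfrac14\delta^{-4}).
\]

\emph{Step 4: all $J$ together.} If $\mathcal L_J\cap\mathcal L_{J'}\ne\emptyset$, then $J$ and $J'$ are nested and the ratio of their lengths is between $\delta^8$ and $\delta^{-8}$. So $B_J$ shares variables with at most $2\delta^{-8}+8a$ other events. For $\delta_1$ small enough, the local lemma shows that no finite collection of the $B_J$ covers $[0,1]^{\mathcal A}$. This space is compact and the $B_J$ are open, so some $t$ lies in none of them.
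\end{proof}

We now pass to arbitrary intervals and add the option of smoothing.

\begin{lem}\label{lem:correction}
For every $N\in[1,\infty]$ there is a homeomorphism $\psi$ with $\psi(0)=0$ and $\|\psi'-1\|_\infty\le\eta$ such that
\[
\bigg|\int_Jf(y)e(\xi\psi(y))\,dy\bigg|\le C\delta|J|
\]
for all intervals $J\subset\R$ and all real $\xi$ with $|J|\le2$, $|\xi|\le N$ and $\eta|\xi||J|\ge\delta^{-12}$. If $N<\infty$, then $\psi\in C^1$ and $\psi'$ is $2\eta N$-Lipschitz.
\end{lem}

\begin{proof}
Let $u=u_t$ be given by lemma \ref{lem:dyadic}. Given $J$ and $\xi$, let $\ell$ be a power of two with $\delta^{-11}\le\eta|\xi|\ell\le2\delta^{-11}$. Then $\ell\le2\delta|J|\le1$. Up to a set of measure at most $2\ell$, the interval $J$ is a disjoint union of integer translates of dyadic intervals of length $\ell$. An integer translation does not change $|T|$, so $|T(J,\xi,u)|\le C\delta|J|$. For $N=\infty$ we take $\psi(y)=y+u(y)$.

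For $N<\infty$ put $\widetilde u(y)=N\int_0^{1/N}u(y+s)\,ds$. Its derivative, $N(u(y+1/N)-u(y))$, is bounded by $\eta$ and is $2\eta N$-Lipschitz. Further, $|\xi|\,\|\widetilde u-u\|_\infty\le\eta\le\delta$ when $|\xi|\le N$. By (\ref{eq:stable}) we may take $\psi(y)=y+\widetilde u(y)-\widetilde u(0)$.
\end{proof}

\section{Composing the corrections}\label{sec:compose}

Let $\eps\le\frac12$ be a power of two. Starting from the absolute constant $\delta_1$, define
\[
\delta_{j+1}\coloneqq\delta_j^2,\qquad\eta_j\coloneqq\eps\delta_j^{13},\qquad M_j\coloneqq2\eps^{-1}\delta_j^{-25}.
\]
These numbers satisfy
\begin{equation}\label{eq:params}
\eta_jM_j=2\delta_j^{-12},\qquad\eta_{j+1}M_j=2\delta_j.
\end{equation}
The first relation will make the $j^{\textrm{th}}$ correction effective over $M_j$ periods. The second will make all later corrections negligible there.

\begin{lem}\label{lem:decay}
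Let $f$ be measurable with $|f|\le1$, and let $1\le N_1\le N_2\le\dotsb\le\infty$. There is a homeomorphism $\phi$ with $\|\phi'-1\|_\infty\le\eps$ such that, for every $j$,
\begin{equation}\label{eq:decay}
\bigg|\int_If(\phi(x))e(\xi x)\,dx\bigg|\le C\delta_j^{1/2}|I|\bigg(\frac{M_j}{|\xi||I|}\bigg)^{1/50}
\end{equation}
for all intervals $I$ and all real $\xi$ with $|I|\le1$, $|\xi|\le N_j$ and $|\xi||I|\ge M_j$. If all the $N_j$ are finite, then $\phi$ is a $C^1$ diffeomorphism and
\begin{equation}\label{eq:modulus}
\omega_{\phi'}(h)\le C\sum_{j=1}^\infty\eta_j\min\{1,N_jh\}.
\end{equation}
\end{lem}

\begin{proof}
Let $f_1=f$. Given $f_j$, let $\psi_j$ be the homeomorphism provided by lemma \ref{lem:correction} for $f_j$, $\delta_j$, $\eta_j$ and $N_j$, and let $f_{j+1}=f_j\circ\psi_j^{-1}$. The difference quotients of $\psi_m\circ\dotsb\circ\psi_j$ lie between the two products $\prod_{i\ge j}(1\pm\eta_i)$, hence in $[1-2\eta_j,1+2\eta_j]$. Since $|\psi_m(y)-y|\le\eta_m$, the uniform limit
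\[
\Theta_j\coloneqq\lim_{m\to\infty}\psi_m\circ\dotsb\circ\psi_j
\]
exists. It is a homeomorphism with $\|\Theta_j'-1\|_\infty\le2\eta_j$, and $\Theta_j=\Theta_{j+1}\circ\psi_j$. We define $\phi=\Theta_1^{-1}$ and $g=f\circ\phi$. Then $\|\phi'-1\|_\infty\le4\eta_1\le\eps$, and $g=f_j\circ\Theta_j^{-1}$ for every $j$.

We claim that, for $I$ and $\xi$ as in the statement,
\begin{equation}\label{eq:level}
\bigg|\int_Ig(x)e(\xi x)\,dx\bigg|\le C\delta_j|I|.
\end{equation}
By subdividing $I$ we may assume that $M_j\le|\xi||I|\le2M_j$. Let $J=\Theta_j^{-1}(I)$, so that $\frac12|I|\le|J|\le2|I|$. Then
\[
\int_Ig(x)e(\xi x)\,dx=\int_Jf_j(y)e(\xi\Theta_j(y))\Theta_j'(y)\,dy.
\]
Replacing $\Theta_j'$ by $1$ costs at most $2\eta_j|J|\le4\delta_j|I|$. The function $\Theta_j-\psi_j=\Theta_{j+1}\circ\psi_j-\psi_j$ is $4\eta_{j+1}$-Lipschitz, so the oscillation of $\xi(\Theta_j-\psi_j)$ on $J$ is at most $16\eta_{j+1}M_j=32\delta_j$. Thus the left hand side of (\ref{eq:level}) is at most $|\int_Jf_je(\xi\psi_j)|+C\delta_j|I|$. By (\ref{eq:params}) we have $\eta_j|\xi||J|\ge\delta_j^{-12}$, so lemma \ref{lem:correction} applies and gives (\ref{eq:level}).

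Now let $i\ge j$ be the index with $M_i\le|\xi||I|<M_{i+1}=2\eps^{-1}\delta_i^{-50}$. Since $|\xi|\le N_j\le N_i$, we may use (\ref{eq:level}) with $i$ in place of $j$. This proves (\ref{eq:decay}), because
\[
\delta_i\le\bigg(\frac{2}{\eps|\xi||I|}\bigg)^{1/50}=\delta_j^{1/2}\bigg(\frac{M_j}{|\xi||I|}\bigg)^{1/50}.
\]

Finally, assume that all the $N_j$ are finite. By the chain rule,
\[
\log(\psi_m\circ\dotsb\circ\psi_1)'=\sum_{j=1}^m(\log\psi_j')\circ\psi_{j-1}\circ\dotsb\circ\psi_1.
\]
The $j^{\textrm{th}}$ term is bounded by $C\eta_j$ and is $C\eta_jN_j$-Lipschitz. So the series converges uniformly, $\Theta_1$ is a $C^1$ diffeomorphism, and the bound (\ref{eq:modulus}) holds for $\log\Theta_1'$. It passes to $\phi'=\exp(-(\log\Theta_1')\circ\phi)$ since $\phi$ is $2$-Lipschitz.
\end{proof}

To get from here to the partial sums we recall two classical facts, see e.g.\ \cite{B64,Z59}. The computation of the Lebesgue constants shows that the Dirichlet kernel $D_n(t)=\sin((2n+1)\pi t)/\sin\pi t$ satisfies
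\begin{equation}\label{eq:Lebesgue}
\int_{-r}^r|D_n|=\frac4{\pi^2}\log(2+nr)+O(1),\qquad0<r\le\tfrac12.
\end{equation}
For each $n\ge1$, Jackson's kernel $K_n$ is a nonnegative trigonometric polynomial of degree at most $n$ and integral $1$, such that for every continuous $g$,
\begin{equation}\label{eq:Jackson}
\|g-K_n*g\|_\infty\le C\omega_g(1/n).
\end{equation}

\begin{lem}\label{lem:sums}
Let $n\ge1$, $\xi=n+\frac12$, $M\ge2$ and $\beta>0$. Let $g$ be a bounded function such that
\[
\bigg|\int_Ig(x)e(\pm\xi x)\,dx\bigg|\le\beta|I|\bigg(\frac M{\xi|I|}\bigg)^{1/50}\qquad\text{whenever }M/\xi\le|I|\le1.
\]
Then
\begin{equation}\label{eq:sums1}
\|S_ng\|_\infty\le\Big(\frac4{\pi^2}\log M+C\Big)\|g\|_\infty+C\beta.
\end{equation}
If $g$ is continuous, then also
\begin{equation}\label{eq:sums2}
\|S_ng-g\|_\infty\le C\omega_g(1/n)\log M+C\beta.
\end{equation}
\end{lem}

\begin{proof}
Write $S_ng(x)=\int_{-1/2}^{1/2}g(x+t)D_n(t)\,dt$ and let $r=\min\{M/\xi,\frac12\}$. By (\ref{eq:Lebesgue}), the part $|t|\le r$ is bounded by the first term in (\ref{eq:sums1}). If $r<\frac12$, let $G(t)=\int_0^tg(x+s)\sin(2\pi\xi s)\,ds$. By assumption $|G(t)|\le\beta t(r/t)^{1/50}$ on $[r,\frac12]$, so an integration by parts gives
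\[
\bigg|\int_r^{1/2}\frac{G'(t)}{\sin\pi t}\,dt\bigg|\le C\beta+C\beta\int_r^{1/2}\Big(\frac rt\Big)^{1/50}\frac{dt}t\le C\beta.
\]
Negative $t$ are treated in the same way, and (\ref{eq:sums1}) follows.

The assumption on $g$ is inherited by its translates, and hence by their average $K_n*g$. So $\rho=g-K_n*g$ satisfies it with $2\beta$. Since $S_ng-g=S_n\rho-\rho$, we get (\ref{eq:sums2}) from (\ref{eq:sums1}) and (\ref{eq:Jackson}).
\end{proof}

\begin{proof}[Proof of the upper bound in theorem \ref{thm:bounded}]
Decreasing $\eps$ by a factor of at most $2$, we may assume that it is a power of two. Apply lemma \ref{lem:decay} with all $N_j=\infty$. Its case $j=1$ allows us to use (\ref{eq:sums1}) for every $n\ge1$, with $M=M_1=C/\eps$ and $\beta=C$. The case $n=0$ is trivial.
\end{proof}

From here on we use the fact that, by subadditivity, every modulus satisfies
\begin{equation}\label{eq:subadd}
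\min\{1,Nh\}\,\Omega(1/N)\le2\Omega(h)\qquad\forall N,h>0.
\end{equation}
None of the three statements in theorem \ref{thm:sharp} is affected when $\Omega$ is multiplied by a constant, so we assume that $\Omega(1)=1$.

\begin{proof}[Proof of (i)$\Rightarrow$(ii) in theorem \ref{thm:sharp}, and of theorem \ref{thm:main}]
We may assume that $|f|\le1$ and that $\eps\le\frac12$ is a power of two. Choose $N_j\ge1$ with $\Omega(1/N_j)=\delta_j$. These numbers increase to infinity. Let $\phi$ be the $C^1$ diffeomorphism given by lemma \ref{lem:decay}. By (\ref{eq:modulus}) and (\ref{eq:subadd}),
\[
\omega_{\phi'}(h)\le C\eps\sum_j\delta_j^{12}\,\Omega(h)\le C\eps\Omega(h),
\]
and the constant is immaterial since $\eps$ is arbitrary.

For $n\ge N_1$, let $j\ge2$ be the index with $N_{j-1}<n+\frac12\le N_j$. Then
\[
\delta_j\le\Omega(1/n)\le2\Omega(1/N_{j-1})=2\delta_j^{1/2}.
\]
We apply (\ref{eq:sums2}) to $g=f\circ\phi$ with $M=M_j$ and $\beta=C\delta_j^{1/2}$. Since $\omega_g\le2\omega_f$, this gives
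\[
\|S_n(f\circ\phi)-f\circ\phi\|_\infty\le C\omega_f(1/n)\log\frac{1}{\eps\Omega(1/n)}+C\sqrt{\Omega(1/n)}.
\]
Under (i) the right hand side tends to $0$, which proves (ii). As explained in the introduction, theorem \ref{thm:main} is a special case.
\end{proof}

\section{Resonance}\label{sec:resonance}

All the negative results rest on the mechanism of the Kahane--Katznelson example: a change of variable which is nearly affine over many periods of a sine wave cannot destroy its resonance with a Dirichlet kernel.

\begin{proof}[Proof of the lower bound in theorem \ref{thm:bounded}]
Let $n=\lceil1/\eps\rceil$ and $f=\operatorname{sign}D_n$, and let $\|\phi'-1\|_\infty\le\eps$. After a translation of the variable we may assume that $\phi(0)=0$, so that $|\phi(t)-t|\le\eps|t|$. Since $|D_n'(s)|\le Cn/|s|$ for $|s|\le\frac34$, we get $|D_n(t)-D_n(\phi(t))|\le Cn\eps\le C$ for $|t|\le\frac12$. Hence, by (\ref{eq:Lebesgue}),
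\[
S_n(f\circ\phi)(0)\ge\int_{-1/2}^{1/2}|D_n(\phi(t))|\,dt-C\ge\frac{\|D_n\|_1}{1+\eps}-C\ge\frac4{\pi^2}\log\frac1\eps-C.\qedhere
\]
\end{proof}

For theorem \ref{thm:sharp} we need to detect resonance on a short interval, whatever happens outside it. A de la Vall\'ee Poussin mean does this.

\begin{lem}\label{lem:resonance}
Let $0<r\le\frac12$ and $\xi\ge10/r$. There is a kernel $V$, which is an average of Dirichlet kernels $D_i$ with $i\ge\xi/2$, with the following properties.
\begin{enumerate}[(i)]
\item $\|V*g-g\|_\infty\le C\omega_g(1/\xi)\log(\xi r)$ for every continuous $g$.
\item If $g$ is real, $|g|\le1$ and $|g(x_0+t)-\sin(2\pi\xi|t|)|\le\frac1{10}$ for all $|t|\le r$, then $(V*g)(x_0)\ge\frac14\log(\xi r)-C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=\lfloor\xi\rfloor$ and $R=\lfloor1/r\rfloor$, so that $m-R\ge\xi/2$, and put
\[
V\coloneqq\frac1{2R+1}\sum_{|i|\le R}D_{m+i}=\frac{D_mD_R}{2R+1}.
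\]
For $|t|\le r$ we have $|1-D_R(t)/(2R+1)|\le2\pi R|t|$, and therefore $|V(t)-D_m(t)|\le CR$. For $r<|t|\le\frac12$ we have $|V(t)|\le C/(Rt^2)$. So
\begin{equation}\label{eq:local}
\int_{|t|\le r}|V-D_m|+\int_{r<|t|\le1/2}|V|\le C.
\end{equation}
In particular $\|V\|_1\le C\log(\xi r)$, by (\ref{eq:Lebesgue}). Convolution with $V$ preserves the polynomial $K_{m-R}*g$, so (i) follows from (\ref{eq:Jackson}).

For (ii), note that $D_m(t)=\sin(2\pi\xi t)/(\pi t)+O(1)$ on $[-\frac12,\frac12]$. With (\ref{eq:local}) this gives
\[
(V*g)(x_0)\ge\frac2\pi\int_{1/\xi}^r\frac{\sin^2(2\pi\xi t)-\frac1{10}}{t}\,dt-C\ge\frac4{5\pi}\log(\xi r)-C,
\]
and $\frac{4}{5\pi}>\frac14$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{thm:sharp}]
Clearly (ii) implies (iii). We assume that (i) fails and construct an $f$ which violates (iii).

By subadditivity and monotonicity, there are a $c_0>0$ and arbitrarily large powers of two $n$ with $\omega(1/n)\log(1/\Omega(1/n))\ge c_0$. Since $\Omega(1/n)\ge1/n$, for these $n$ we have $n\omega(1/n)\ge c_0n/\log n\to\infty$. We may therefore choose among them a sequence $4\le n_1<n_2<\dotsb$ so sparse that the numbers $a_k\coloneqq\omega(1/n_k)$ and $\Omega_k\coloneqq\Omega(1/n_k)$ satisfy
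\begin{equation}\label{eq:sparse}
\sum_{i<k}a_in_i\le\min\{a_kn_k,\Omega_k^{-1/2}\},\qquad\sum_{i>k}a_i\le\frac{a_k}k.
\end{equation}
Let $L_k$ be the largest power of two not exceeding $\Omega_k^{-1/3}$. Then $1\le L_k\le n_k^{1/3}$, so $2L_k$ divides $n_k$. Let $F_k$ be the function of period $2L_k/n_k$ which equals $\sin(2\pi n_k|y|)$ for $|y|\le L_k/n_k$. It is a $2\pi n_k$-Lipschitz function on $\T$. Our example is
\[
f\coloneqq\sum_{k=1}^\infty a_kF_k.
\]
For $1/n_{k+1}<h\le1/n_k$, (\ref{eq:sparse}) and the inequality (\ref{eq:subadd}) for $\omega$ give
\[
\omega_f(h)\le4\pi ha_kn_k+4a_{k+1}\le C\omega(h).
\]

Now let $\phi$ be an absolutely continuous homeomorphism with $\|\phi'(\cdot+h)-\phi'\|_1=O(\Omega(h))$. In the rest of the proof, constants may depend on $\phi$. The periodic function $x\mapsto\phi(x+h)-\phi(x)$ has mean $h$ and total variation at most $C\Omega(h)$. Hence
\begin{equation}\label{eq:phimod}
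\omega_\phi(h)\le h+C\Omega(h)\le C\Omega(h),\qquad h\le1.
\end{equation}
Fix an $A\ge1$ for which the set $\{x:1/A\le\phi'(x)\le A\}$ has positive measure.

Let $k$ be large and put $\ell=4AL_k/n_k$. By Fubini's theorem this set contains a point $x_1$ with
\[
\int_{-\ell}^\ell|\phi'(x_1+h)-\phi'(x_1)|\,dh\le C\ell\,\Omega(\ell)\le\frac{CL_k^2\Omega_k}{n_k}\le\frac{C\Omega_k^{1/3}}{n_k}\le\frac1{200n_k}.
\]
So on $[x_1-\ell,x_1+\ell]$ the map $\phi$ is within $1/(200n_k)$ of an affine map of slope $\lambda\coloneqq\phi'(x_1)\in[1/A,A]$. In particular, the image of $[x_1,x_1+\frac34\ell]$ has length at least $2L_k/n_k$. Hence this interval contains a point $x_0$ with $\phi(x_0)\in(2L_k/n_k)\Z$.

Put $\xi=\lambda n_k$ and $r=L_k/\xi\le\frac14\ell$. For $|t|\le r$ we have $|\phi(x_0+t)-\phi(x_0)-\lambda t|\le1/(100n_k)$, and therefore
\[
|F_k(\phi(x_0+t))-\sin(2\pi\xi|t|)|\le\frac{2\pi}{100}<\frac1{10}.
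\]
Let $V$ be the kernel of lemma \ref{lem:resonance}, and write $g=f\circ\phi=a_kF_k\circ\phi+\rho$. By (\ref{eq:sparse}) and (\ref{eq:phimod}),
\[
\omega_\rho(1/\xi)\le2\pi\Omega_k^{-1/2}\omega_\phi(A/n_k)+\frac{2a_k}k\le C\Omega_k^{1/2}+\frac{2a_k}k=o(a_k),
\]
where the last step uses $a_k\ge c_0/\log(1/\Omega_k)$. We apply part (ii) of the lemma to $F_k\circ\phi$, which vanishes at $x_0$, and part (i) to $\rho$. Since $\xi r=L_k\to\infty$, we get
\[
(V*g)(x_0)-g(x_0)\ge\big(\tfrac14-o(1)\big)a_k\log L_k\ge\frac{c_0}{12}-o(1).
\]
But $V*g$ is an average of partial sums $S_ig$ with $i\ge n_k/(2A)$, and $n_k\to\infty$. Hence $g\notin U$.
\end{proof}

\begin{rmrk*}
The map in theorem \ref{thm:bounded} cannot in general be a $C^1$ diffeomorphism. Take disjoint arcs $[y_k-L_k/n_k,y_k+L_k/n_k]$ such that every integer $L\ge20$ occurs infinitely often among the $L_k$. Let $f(y)=\sin(2\pi n_k|y-y_k|)$ on the $k^{\textrm{th}}$ arc, and $f=0$ elsewhere. Given a $C^1$ diffeomorphism $\phi$ and an $L$, consider large $k$ with $L_k=L$, and put $x_0=\phi^{-1}(y_k)$, $\xi=n_k\phi'(x_0)$ and $r=L/(2\xi)$. For $|t|\le r$,
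\[
n_k|\phi(x_0+t)-y_k-\phi'(x_0)t|\le n_kr\,\omega_{\phi'}(r)\to0\qquad\text{as }k\to\infty.
\]
So lemma \ref{lem:resonance}(ii) gives $\sup_n\|S_n(f\circ\phi)\|_\infty\ge\frac14\log(L/2)-C$, and $L$ is arbitrary. This argument needs waves of a fixed amplitude at arbitrarily small scales, which is why it does not apply to a continuous $f$.
\end{rmrk*}

\end{document}
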